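\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hz}{\hat z}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[The dynamical Bogomolov conjecture]{On the dynamical Bogomolov conjecture for polarized endomorphisms}
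\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Zhang's dynamical Manin--Mumford and Bogomolov conjectures over $\Qbar$, for subvarieties of any dimension and codimension, outside an exceptional case. If a subvariety of canonical height zero is not preperiodic under a polarized endomorphism of degree $d$, then on the closure of its orbit either the smallest Lyapunov exponent equals $\frac12\log d$, or that exponent is at most $\log d$ and the derivative preserves a real structure. The main ingredient is a rigidity theorem for measures of maximal entropy in higher dimension.
\end{abstract}
\maketitle

\section{Introduction}

Zhang \cite{Zh1,Zh2} conjectured that a subvariety with a Zariski dense set of preperiodic points for a polarized endomorphism, or merely with a generic sequence of small points, is preperiodic. Ghioca, Tucker and Zhang \cite{GTZ} found counterexamples coming from complex multiplication. One expects the statement to survive for maps that do not resemble endomorphisms of groups.

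For split maps of $(\bP^1)^n$ this is a theorem of Ghioca, Nguyen and Ye \cite{GNY1,GNY2}. Mavraki and Schmidt \cite{MS} obtained uniform and relative versions in one-parameter families, and arbitrary families of split maps are treated in \cite{DM,JY,JX}. All of these works rest on the rigidity of Julia sets in dimension one. Beyond split maps and groups, the known cases include lifts of Frobenius \cite{Xie}, regular polynomial maps of the plane under a condition at infinity \cite{DFR}, and statements about general or very general maps \cite{Fa2,GT}.

Here we treat arbitrary polarized endomorphisms and arbitrary subvarieties. The main results are Theorems \ref{main} and \ref{rigidity}. We first give a special case which can be stated without preparation.

\begin{theorem}\label{poly}
Let $f$ be a polynomial endomorphism of $\mathbb A^n$ of degree $d\ge2$, defined over $\Qbar\subset\C$, which extends to an endomorphism of $\bP^n$. Assume that $\|Df_z(v)\|>d\|v\|$ for all $v\neq0$ and all $z\in\C^n$ with bounded orbit. Then every irreducible subvariety of $\mathbb A^n$ containing a generic sequence of small points is preperiodic.
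\end{theorem}

\subsection{Setup}
A \emph{polarized system} $(V,f)$ of degree $d\ge2$ is an irreducible projective variety with an endomorphism such that $f^*L\simeq L^{\otimes d}$ for some ample $L$. We fix an arbitrary embedding $\Qbar\subset\C$. An irreducible subvariety $Z$ has \emph{height zero} if it contains a generic sequence of $\Qbar$-points whose canonical heights tend to $0$. This holds when its preperiodic points are dense. By \cite{Zh1} it is equivalent to $\hat h_f(Z)=0$.

Let $k=\dim V$, let $T$ be the Green current in the class of $L$, and let $\mu$ be the probability measure proportional to $T^k$. Its distinct Lyapunov exponents $\chi_1>\dots>\chi_{\min}$ satisfy $\chi_{\min}\ge\frac12\log d$ \cite{BD,Gu}. Over the natural extension of $(V,f,\mu)$, the derivative of $f$ preserves the Oseledets splitting $\bigoplus E_i$. Its \emph{algebraic hull} is the smallest real algebraic subgroup of $\prod \mathrm{GL}(E_i)$ to which this cocycle can be measurably reduced \cite[\S9.2]{Zi}. Let $\bT$ be the compact torus that acts on each $E_i$ by a scalar of modulus one.

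\begin{definition}\label{ordinary}
The system $(V,f)$ is \emph{real} if its algebraic hull does not contain $\bT$. It is \emph{exceptional} if
\begin{enumerate}
\item $\chi_{\min}=\frac12\log d$; or
\item it is real and $\chi_{\min}\le\log d$.
\end{enumerate}
Otherwise it is \emph{ordinary}.
\end{definition}

These properties are unchanged if we normalize $V$ or iterate $f$. When the exponents are simple, being real means that the extension by the arguments of the derivatives along the $E_i$ is not ergodic. On $\bP^1$, condition (1) characterizes Latt\`es maps \cite{Zd}, and power and Chebyshev maps satisfy (2). The examples of \cite{GTZ} satisfy (1).

\subsection{The dynamical Bogomolov conjecture for ordinary systems}

\begin{theorem}\label{main}
Let $(V,f)$ be an ordinary polarized system over $\Qbar$. If $Z\subsetneq V$ has height zero, then $\bigcup_{n\ge0} f^n(Z)$ is not Zariski dense in $V$.
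\end{theorem}

\begin{corollary}\label{cor}
Let $(X,f)$ be any polarized system over $\Qbar$ and let $Z\subset X$ have height zero. Then either $Z$ is preperiodic, or every irreducible component of $\bigcap_n\overline{\bigcup_{i\ge n}f^i(Z)}$ is a periodic subvariety whose return map is exceptional.

In particular, the dynamical Manin--Mumford and Bogomolov conjectures hold in their original form for all subvarieties of $X$ if no periodic subvariety of dimension at least $2$ is exceptional.
\end{corollary}

A counterexample to Zhang's conjectures is thus exceptional for every complex embedding. We do not classify exceptional systems or their subvarieties of height zero, and we do not claim that they all come from groups. That part of the problem is left open here.

\subsection{Laminations of the measure of maximal entropy}
In the limit, the iterates of $Z$ decompose $\mu$ along $p$-dimensional submanifolds $W$ of the unstable manifolds, with conditional measures $T^p|_W$. We call such a decomposition a \emph{maximal lamination} (Definition \ref{lam}). The leaf $W$ through a point $z$ may depend on the past of $z$, and it varies only measurably.

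By an \emph{invariant family} we mean an irreducible subvariety of the Chow variety of $V$ whose members cover $V$, whose general member is irreducible of dimension $r$ with $0<r<k$, and whose general member is mapped onto a member by some fixed iterate of $f$.

\begin{theorem}\label{rigidity}
Let $(V,f)$ be a normal ordinary polarized system over $\C$ with a maximal lamination of dimension $p$, where $0<p<k$. Then there is an invariant family such that, with positive probability, $T_zW$ contains the tangent space of a member through $z$.
\end{theorem}

This takes the place that the theorems of Levin \cite{Lev}, Levin--Przytycki \cite{LP} and Mavraki--Schmidt \cite[Theorem 1.10]{MS} have for split maps.

\subsection{Outline of the proofs}
Two nearby leaves may diverge polynomially. We show that such a shear forces a continuous symmetry of a transverse measure, and that a symmetry makes $f$ exceptional by Gromov's volume argument \cite{Gr}. The idea of deriving invariance from polynomial divergence is Ratner's \cite{Ra}; we follow its use with leafwise measures by Einsiedler--Katok \cite{EK} and Lindenstrauss \cite{Li}. Our holonomies are not isometric, and we deal with this through a coupling of small entropy.

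Without shear, each past determines a holomorphic foliation. We compare two pasts, as in the drift arguments of \cite{BQ,EM}, by a rescaling in the spirit of \cite{Lev}. This gives a single foliation. It turns out to be algebraic, and its slopes provide the invariant family.

The arithmetic input is Yuan's equidistribution theorem. As in \cite{MS}, it is applied several times. To construct the lamination we lift the iterates of $Z$ to jet spaces, a device that goes back to McQuillan \cite{McQ} and Dinh \cite{Di}.

\subsection{Structure of the paper}
Section \ref{prelim} collects the background. Symmetries of the space of leaves are excluded in \S\ref{leaves} and shear is excluded in \S\ref{shear}. Theorem \ref{rigidity} is proved in \S\ref{foliation}, Theorem \ref{main} and Corollary \ref{cor} in \S\ref{small}, and Theorem \ref{poly} in \S\ref{appl}.

\section{Preliminaries}\label{prelim}

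Let $(V,f)$ be a normal polarized system. By \cite{Fa1}, its periodic points are Zariski dense and, after replacing $L$ by a power, $f$ extends to a projective space $\bP$ in which $L$ embeds $V$. Let $\omega$ be the Fubini--Study form. Then $d^{-n}f^{n*}\omega\to T$ with uniform convergence of potentials, and $T$ has H\"older potentials. The measure $\mu$ satisfies $f^*\mu=d^k\mu$ and integrates quasi-plurisubharmonic functions. The preimages of almost every point equidistribute to $\mu$, so $\mu$ is exact. See \cite{DS}, and apply \cite{Gu} on a resolution of $V$.

If $Z$ has height zero and dimension $p$, Yuan's theorem \cite{Yu} says that the Galois orbits of any generic small sequence in $Z$ equidistribute to the probability measure $\mu_Z$ proportional to $T^p\wedge[Z]$.

\subsection{Unstable manifolds}
Let $(\hat V,\sigma,\hat\mu)$ be the natural extension. Its points are the full orbits $\hz=(z_n)$, and we write $z=z_0$. The logarithm of the distance to the singular and critical sets is integrable, so the normal form theorem \cite[Theorem 1.3]{BDM} applies to the inverse branches along almost every orbit. It gives the following description.

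The set $U=U(\hz)$ of orbits that approach $\hz$ exponentially in the past is a copy of $T_zV=\bigoplus E_i$ with origin $\hz$. The projection $U\to V$ is holomorphic and tangent to the identity. We use it to pull back $\omega$, $T$ and $\mu$ to $U$. Give linear forms on $E_i$ the \emph{weight} $\chi_i$; the word \emph{homogeneous} always refers to weights. Then $\sigma:U(\hz)\to U(\sigma\hz)$ is a homogeneous polynomial automorphism. On homogeneous polynomials of weight $a$, the cocycle $P\mapsto P\circ\sigma^{-1}$ has the single exponent $-a$.

The grading depends on the origin in $U$, but the filtration by weight does not. Indeed, the top weight of a function $P$ is the limit as $\eps\to0$ of the exponential growth rate of $\sup|P\circ\sigma^n|$ on the ball of radius $e^{-\eps n}$ about $\sigma^{-n}\hz$.

We often use the following consequence of Poincar\'e recurrence.
\begin{equation}\label{graded}
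\text{An equivariant measurable subbundle is graded by the Oseledets splitting.}
\end{equation}
It holds over any invertible measure-preserving extension, because the forward images of a subspace approach the set of graded subspaces. Applied to ideals, it shows that equivariant subvarieties are homogeneous.

The construction of Ledrappier--Strelcyn \cite{LS} (see \cite{Du} in the holomorphic setting) gives a measurable partition $\xi$ of $\hat V$ with the following properties. Almost every atom $\xi(\hz)$ is a bounded subset of $U(\hz)$ containing a neighborhood of $\hz$. The partitions $\xi_n=\sigma^{-n}\xi$ increase. The atoms $\xi_n(\hz)$ shrink to $\hz$ as $n\to\infty$ and exhaust $U(\hz)$ as $n\to-\infty$. Since $\mu$ has constant Jacobian, the conditional measure of $\hat\mu$ on an atom is the normalized restriction of $\mu$.

\begin{definition}\label{lam}
Let $\Omega$ be the set of pairs $y=(\hz,W)$, where $W\subset U(\hz)$ is a smooth homogeneous subvariety of dimension $p$. A \emph{maximal lamination} is an ergodic $\sigma$-invariant probability measure $\nu$ on $\Omega$, projecting to $\hat\mu$, such that the law of $\hz$ given $\xi(\hz)$ and $W$ is the normalized restriction of $T^p$ to $W\cap\xi(\hz)$.
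\end{definition}

\subsection{Invariant families}
Consider an invariant family and replace $f$ by the corresponding iterate. Let $Y$ be the normalization of the family, $\Gamma\subset V\times Y$ the incidence variety, and $\mathrm{pr}:\Gamma\to V$ the projection.

\begin{lemma}\label{family}
Assume that $(V,f)$ is defined over $\Qbar$.
\begin{enumerate}
\item $Y$ and $\Gamma$ are polarized systems of degree $d$ over $\Qbar$. In particular, there are only countably many invariant families.
\item $\mathrm{pr}$ is generically finite, and $f_\Gamma$ maps $\mathrm{pr}^{-1}(x)$ onto $\mathrm{pr}^{-1}(f(x))$ for every $x$.
\item If $V$ is ordinary, then so is $Y$.
\item Let $Z\subset V$ have height zero and dense orbit, and let $Z'$ be a component of $\mathrm{pr}^{-1}(Z)$ dominating $Z$. Then $Z'$ and its image in $Y$ have height zero and dense orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
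(1) Comparing degrees gives $f_*C=d^rC'$ for a general member $C$, where $C'$ is a member. This relation is closed, so it defines a morphism $f_Y$ by Zariski's main theorem. The Chow line bundle $M=\langle L,\dots,L\rangle$ is ample and satisfies $f_Y^*M^{d^r}\simeq M^{d^{r+1}}$, so a power of $M$ polarizes $f_Y$. Periodic members are therefore dense in $Y$. They are defined over $\Qbar$, being the closures of their periodic points. Hence so is $Y$.

(2) If $(x',C')\in\Gamma$ is general, then $C'$ is smooth at $x'$ and $f$ is \'etale over $x'$. So $(x',C')$ has at most one preimage above each point of $f^{-1}(x')$. Thus $d^{\dim\Gamma}\le d^k$, which gives $\dim\Gamma=k$, and $f_\Gamma$ is bijective on general fibers. Since $V$ is normal, $f$ is universally open, so every component of $V\times_{f,V}\Gamma$ dominates $\Gamma$. The proper map $(\mathrm{pr},f_\Gamma):\Gamma\to V\times_{f,V}\Gamma$ therefore has dense image and is onto.

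(3) By equidistribution of preimages, $\mu_\Gamma$ projects to $\mu$ and to $\mu_Y$. By (2), $\hat\Gamma$ is a finite extension of $\hat V$. So it has the same exponents, and its hull has the same identity component. The derivative cocycle of $Y$, pulled back to $\hat\Gamma$, is a quotient of that of $\Gamma$. Hence the exponents of $Y$ are among those of $V$, and $Y$ is not real unless $V$ is.

(4) By (2), the open set $V_0$ over which $\mathrm{pr}$ is finite is totally invariant, so it meets $Z$. For large $c$, the bundle $cL-M$ has no base point over $V_0$. Thus $h_M\le ch_L+O(1)$ there, and iterating gives $\hat h_M\le c\hat h_L$. This proves the claim on heights. The orbit of $Z'$ is dense because $\dim\Gamma=\dim V$.
\end{proof}

\section{The space of leaves and its symmetries}\label{leaves}

In \S\S\ref{leaves}--\ref{foliation} we work under the assumptions of Theorem \ref{rigidity} and put $q=k-p$. Statements about $y\in\Omega$ hold almost everywhere. By ergodicity, the dimensions and weights of equivariant objects are constant. We write $H$ for entropy and $I$ for mutual information.

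\subsection{Types}
Let $\cO$ be the space of polynomials on $U$ of weight at most $\chi_1$, and let $I_W\subset\cO$ consist of those that vanish on $W$. The \emph{type} of $W$ is $\tau=\gr I_W\subset\gr\cO$. It does not depend on the origin, and $(\hz,\tau)$ determines $y$. Choose homogeneous coordinates $(x,u)\in\C^p\times\C^q$ with $W=\{u=0\}$. By elimination, the irreducible $p$-dimensional subvarieties of type $\tau$ are the graphs
\begin{equation}\label{graphs}
u_i=P_i(x),\qquad \text{where all terms of $P_i$ have smaller weight than $u_i$.}
\end{equation}
We call these graphs \emph{leaves} and denote their set by $\cL$. Let $\eta$ be the partition of $\Omega$ by $\xi(\hz)$ and $\tau$, and put $\eta_n=\sigma^{-n}\eta$.

The next lemma is a case of Ledrappier's invariance principle \cite{Le}.

\begin{lemma}\label{type}
Given $\xi(\hz)$, the point $\hz$ is independent of $\tau$.
\end{lemma}

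\begin{proof}
Trivialize $\gr\cO$ in a $\xi$-measurable way, so that types lie in a fixed product of Grassmannians. Let $\beta$ be a finite partition of this product with null boundaries. Let $X_n$ be the cell containing $\tau$ in a partition of mesh $e^{-\eps n}$ with $e^{O(\eps n)}$ cells.

Each graded piece of $\cO$ has a single exponent. So for $t\le n$ the action of $\sigma^t$ on types, which is determined by $\xi_t$, is $e^{\eps n/2}$-Lipschitz with probability $1-o(1)$. Hence $H(\beta\circ\sigma^t\mid X_n,\xi_t)=o(1)$ uniformly in $t$. The chain rule gives
\[
O(\eps n)\ge\sum_{t<n}I(X_n;\xi_{t+1}\mid\xi_t)\ge n\big(I(\beta;\xi_1\mid\xi)-o(1)\big).
\]
As $\eps$ and $\beta$ are arbitrary, $I(\tau;\xi_1\mid\xi)=0$. The chain rule then gives $I(\tau;\xi_n\mid\xi)=0$ for all $n$.
\end{proof}

\subsection{Transverse measures}
We linearize $\cL$ by Pl\"ucker coordinates. The line $\det\tau$ lies in a single graded piece, say of weight $a$, of the filtered space $\bigwedge^{\dim\tau}\cO$. Let $\cA$ be the affine space of linear lifts of this line to the elements of weight at most $a$. The map $W\mapsto\det I_W$ is a closed embedding $\cL\to\cA$, since the coefficients in \eqref{graphs} are among the Pl\"ucker coordinates. Write $w=w(y)$ for the image of $W$.

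The space $\cA$ depends only on $(U,\tau)$, and $\sigma$ acts on it by affine maps with positive exponents $\alpha_1>\dots>\alpha_s$. The Oseledets splitting $\bigoplus A^i(y)$ of its vector space depends on $y$. The flag $F^j=\bigoplus_{i\le j}A^i(y)$ comes from the weight filtration, so it depends only on $(U,\tau)$. We identify $\cA$ with a standard $\C^n$ in an $\eta$-measurable way, taking $F^\bullet$ to the standard flag.

\begin{lemma}\label{transverse}
There is a Radon measure $m$ on $\cL$, depending only on $(U,\tau)$, such that
\begin{equation}\label{fubini}
\mu=\int T^p|_W\,dm(W)\quad\text{on }U.
\end{equation}
It satisfies $\sigma_*m_y=d^{-q}m_{\sigma y}$, and the conditional measure of $\nu$ on $\eta(y)$ is proportional to $T^p|_{W\cap\xi(\hz)}\,dm(W)$.
\end{lemma}

\begin{proof}
Take the law of $W$ on $\eta_{-n}(y)$ and divide it by $T^p(W\cap\xi_{-n}(\hz))$. By Definition \ref{lam}, these measures are compatible up to scalars on the leaves for which the denominator is positive. The denominator for $n=0$ is bounded below near $w(y)$, since $T$ has continuous potentials and $\hz$ is interior to $\xi(\hz)$. Backward iteration contracts $\cA$. So by recurrence, the denominator is bounded below on any given compact subset of $\cL$ for some $n$. This defines a Radon measure up to a scalar, and Lemma \ref{type} lets us normalize it by \eqref{fubini}. The scaling follows from $f^*T=dT$.
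\end{proof}

For $0\le j\le s$, let $m^j$ be the conditional measure of $m$ on $w+F^j$. It is a Radon measure defined up to a scalar. Let $w+N^j$ be the affine span of its support. Let $\eta^j$ be the partition by $\eta(y)$ and $w+F^j$, and put $\eta^j_n=\sigma^{-n}\eta^j$. Thus $\eta^0$ records the leaf and $\eta^s=\eta$.

The information function of $\eta_1$ given $\eta$ is $k\log d$ plus a coboundary. Given $\eta^0$, it is $p\log d$ plus a coboundary. A coboundary that is bounded below is integrable with mean zero, so
\begin{equation}\label{entropy}
H(\eta_n\mid\eta)=nk\log d,\qquad H(\eta_n\mid\eta^0)=np\log d.
\end{equation}

A \emph{block} is a compact set $\Lambda\subset\Omega$ that avoids the null sets in use, on which the measurable objects in use are continuous, and on which the almost everywhere limits in use are uniform. By the theorems of Lusin and Egorov, blocks have measure as close to $1$ as we like. For instance, if $y,\sigma^ny\in\Lambda$, then $\sigma^n$ multiplies norms in $A^i(y)$ by $e^{\alpha_in+o(n)}$, with a uniform error.

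\subsection{Absence of symmetries}
Give linear forms on $A^i(y)$ the weight $\alpha_i$. Let $\cU(\cA)$ be the unipotent algebraic group of polynomial automorphisms of $\cA$ that preserve the weight filtration and act trivially on the associated graded ring. Define $\cU(W)$ in the same way. Conjugation by $\sigma^{-n}$ contracts these groups to the identity.

\begin{proposition}\label{nosym}
Every element of $\cU(\cA)$ that preserves $m^j$ up to a scalar fixes $w$. Every element of $\cU(W)$ that preserves $T^p|_W$ up to a scalar fixes $\hz$.
\end{proposition}

\begin{proof}
We begin with the first assertion. The stabilizer $G_y$ in question is closed and equivariant. It is connected: otherwise the distance from the identity to its other components would be a positive measurable function tending to $0$ along backward returns to a block. Its orbits are therefore closed real algebraic manifolds carrying an invariant volume, and the conditional measures of $m^j$ on them are equivalent to this volume. Suppose that the orbit $O$ of $w$ has positive dimension. We will show that $f$ is exceptional.

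\emph{Step 1: the variety swept out by $O$.} We have $O\subset\cL$, so $T_wO$ is a real space of polynomial normal fields along $W$. Let $\Theta\subset T_zV/T_zW$ be the space of their values at $\hz$. It is nonzero, because $T^p|_W$ charges no proper subvariety. Let $\rho$ be its real dimension and $h$ the dimension of its complex span.

Let $\mathcal M\subset U$ be the Zariski closure of the union of the leaves in $O$. Parametrize this union by $\operatorname{Lie}(G_y)\times\C^p$ and complexify the first factor. At the point corresponding to a typical $y$, the resulting polynomial map has rank $p+h$. Typical points are Zariski dense, so $\dim\mathcal M=p+h$.

\emph{Step 2: counting atoms.} Let $\beta$ be the sum of the Lyapunov exponents of the real bundle $T_wO$. They are all positive and $\Theta$ is an equivariant quotient, so $\beta\ge\rho\chi_{\min}$. Condition $\nu$ on $\eta^j(y)$ and on $O$. For a large block $\Lambda$ and a suitable $y$, the set $\Lambda\cap\sigma^{-n}\Lambda$ has conditional measure at least $1/2$ for infinitely many $n$. After discarding a small set, we may assume that the conditional measure on $O$ has bounded density.

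Consider the points of $\Lambda\cap\sigma^{-n}\Lambda$ in one atom of $\eta_n$. Their leaves fill a subset of $O$ of volume at most $e^{-\beta n+o(n)}$, and each leaf has $T^p$-mass $O(d^{-pn})$ in the atom. So at least $d^{pn}e^{\beta n-o(n)}$ atoms are met.

The image of each such atom under $\sigma^n$ contains a ball of fixed radius centered on $\sigma^n\mathcal M$. By Lelong's inequality, each atom contributes a fixed positive amount to
\[
\int_{\mathcal M\cap\xi(\hz)}(f^{n*}\omega)^{p+h}.
\]
This integral is $O(d^{(p+h)n})$ by the Chern--Levine--Nirenberg inequality. We conclude that
\begin{equation}\label{gromov}
\rho\,\chi_{\min}\le h\log d .
\end{equation}
Since $\rho\ge h$, we get $\chi_{\min}\le\log d$. If $\Theta$ is a complex subspace, then $\rho=2h$ and $\chi_{\min}=\frac12\log d$.

\emph{Step 3: if $f$ is not real, then $\Theta$ is complex.} Let $\tilde\Theta\subset T_zV$ be the preimage of $\Theta$. It is graded by \eqref{graded}. The laws of $(W,\tilde\Theta)$ given $\hz$ form a family of measures that is equivariant under a cocycle in the group of homogeneous automorphisms of $\C^k$. A real algebraic group acts on the probability measures of a variety with locally closed orbits and algebraic stabilizers \cite[\S3.2]{Zi}. So after a measurable change of coordinates the law is constant, and the cocycle lies in its stabilizer $S$.

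The linear parts of $S$ contain $\bT$. The element $\theta_t\in\bT$ acting on $E_i$ by $e^{\sqrt{-1}\,t\chi_i}$ is central among homogeneous automorphisms, and the kernel of the map to linear parts is unipotent. The Jordan decomposition therefore gives $\theta_t\in S$. Now $\theta_t$ fixes every $W$, and $\tilde\Theta$ is a function of $W$ once $\hz$ is given. Hence $\theta_t\tilde\Theta=\tilde\Theta$ for all $t$, and the graded space $\tilde\Theta$ is complex.

So $f$ is exceptional, a contradiction. For the second assertion, let $O\subset W$ be the orbit of $\hz$, let $\Theta=\tilde\Theta=T_zO$, and let $\mathcal M$ be the Zariski closure of $O$, which has dimension $h$. Condition on $\eta^0(y)$ and $O$. Step 2 applies with the factor $d^{pn}$ removed from both counts, and gives \eqref{gromov} again. Step 3 is unchanged.
\end{proof}

\section{The leaves do not shear}\label{shear}

By \eqref{graded}, $N^j$ is graded. Let $D^j(y)$ be the endomorphism of $N^j$ that acts by $\alpha_i$ on $N^j\cap A^i(y)$. Our goal in this section is the following statement.

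\begin{proposition}\label{noshear}
For every $j$, the operator $D^j$ is constant on the atoms of $\eta^0$.
\end{proposition}

We need three lemmas.

\begin{lemma}\label{zeroone}
Given $\eta^j$, the law of $w$ charges no hyperplane of $w+N^j$. If $D^j$ is not constant on almost every atom of $\eta^0$, then its law given $\eta^0$ charges no point.
\end{lemma}

\begin{proof}
Let $\kappa(y)$ be the largest conditional mass of a hyperplane. If $w(y)$ lies in a hyperplane of positive mass, then $\kappa(\sigma^ny)\to1$ by martingale convergence, so $\kappa(y)=1$ by recurrence. On the other hand, the dimension of the span of the conditional law does not increase along orbits, so it is constant. It equals $\dim N^j$ because the atoms $\eta^j_{-n}(y)$ exhaust $m^j$. Hence $\kappa=0$.

In the same way, a point mass would make $D^j$ constant on a set of atoms of positive measure. That set is forward invariant, hence conull.
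\end{proof}

\begin{lemma}\label{info}
Fix $i$. Let $\psi$ be a measurable map from $\Omega$ to a Euclidean space, and attach to each atom of $\eta^i$ a family $\mathcal H$ of subsets of that space such that
\[
\sup_{K\in\mathcal H}\nu\big(\dist(\psi,K)<\delta\mid\eta^i\big)\to0\quad\text{as }\delta\to0.
\]
Then there are $c,\delta>0$ with the following property. Let $X$ be a random variable defined jointly with $y$. Suppose that for each integer $t\in[a,b]$ there is $K_t\in\mathcal H(\sigma^ty)$, depending only on $X$ and $\eta^i_t(y)$, such that $\dist(\psi(\sigma^ty),K_t)<\delta$ with probability at least $1/4$. Then $I(X;y\mid\eta^i_a)\ge c(b-a)$.
\end{lemma}

\begin{proof}
Let $\theta$ be small. Choose $\delta$ so that the supremum for $3\delta$ is at most $\theta$ outside a set of measure $\theta$. Choose $\ell$ and an $\eta^i_\ell$-measurable map $\psi'$ with $\nu(|\psi-\psi'|>\delta)\le\theta$.

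The event $\dist(\psi'(\sigma^ty),K_t)<2\delta$ has probability at least $1/4-\theta$. It would have probability at most $3\theta$ if $X$ and $\eta^i_{t+\ell}$ were independent given $\eta^i_t$. Therefore
\[
I(X;\eta^i_{t+\ell}\mid\eta^i_t)\ge(\tfrac14-\theta)\log\tfrac1{3\theta}-\log2\ge1 .
\]
Now sum over $t=a,a+\ell,\dots$.
\end{proof}

Let $y,y'$ lie in the same atom of $\eta^0$. In our trivializations, $\sigma^t$ is given by two affine maps $\sigma^t_y$ and $\sigma^t_{y'}$. Put
\[
h_t=\sigma^t_{y'}\circ(\sigma^t_y)^{-1}.
\]
This map depends only on $\eta_t(y)$ and $\eta_t(y')$. It preserves the flag. It takes $w$ and each $m^i$ at $\sigma^ty$ to the corresponding objects at $\sigma^ty'$, the measures being taken up to scalars.

\begin{lemma}\label{matching}
Assume that $D^{j-1}$ is constant on the atoms of $\eta^0$. Let $\Lambda$ be a block and let $\eps>0$. For every large $\ell$ and every multiple $N$ of $\ell$, there is a partition $\mathcal C$ of $\Omega$ that cuts each atom of $\eta^0$ into at most $e^{\eps N}$ pieces and has the following property.

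Suppose that $y,y'$ lie in the same piece, that $t\le N$ is a multiple of $\ell$, and that $y,\sigma^ty\in\Lambda$. Then $h_t|_{N^{j-1}}$, the map $\gr h_t$ induced on $\bigoplus F^i/F^{i-1}$, and their inverses are bounded in terms of $\Lambda$.
\end{lemma}

\begin{proof}
The graded space $N^{j-1}\oplus\bigoplus F^i/F^{i-1}$ is constant on the atom. Suppose that $y,\sigma^ty\in\Lambda$. Pull back the standard norm on each graded piece by $\sigma^t_y$, and divide it by $e^{\alpha t}$, where $\alpha$ is the exponent of that piece. This gives a point $g_t(y)$ of the symmetric space of graded Hermitian norms. For two such times we have $\dist(g_t,g_{t'})\le C+o(|t-t'|)$.

Fix a maximal $1$-separated net in the symmetric space. Let $\mathcal C$ record whether $y\in\Lambda$. If so, let it also record the multiples $t\le N$ of $\ell$ with $\sigma^ty\in\Lambda$, and a nearest net point to each of these $g_t(y)$. Balls in the net grow at most exponentially, so there are at most $e^{\eps N}$ records once $\ell$ is large. Equal records give comparable norms.
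\end{proof}

\begin{proof}[Proof of Proposition \ref{noshear}]
The case $j=0$ is trivial. Suppose that the statement holds for $j-1$ and fails for $j$. By Lemma \ref{zeroone}, Lemma \ref{info} applies to $D^j$ with the family of points, taking $i=0$. It also applies to $w$ with the family of hyperplanes of $w+N^j$, taking $i=j$.

Let $\eps$ be small compared with the resulting constants. Choose a block $\Lambda$ of measure greater than $0.99$, so large that the information function of $\eta_1$ given $\eta$ has integral less than $\eps$ over any event of probability at most $4(1-\nu(\Lambda))$. Then take $\ell$ large, $N$ much larger, and $\mathcal C$ as in Lemma \ref{matching}. Let $y$ and $y'$ be conditionally independent points in the same atom of $\eta^0\vee\mathcal C$, each with law $\nu$. We estimate
\[
\mathsf H=H\big(\eta_N(y')\mid\eta^j_N(y)\big)
\]
in two ways.

\emph{Step 1: the gradings at $y$ and $y'$ differ.} Let $\kappa$ be the smallest gap between the $\alpha_i$. We claim that
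\begin{equation}\label{apart}
\|D^j(y)-D^j(y')\|\ge e^{-\kappa N/2}
\end{equation}
with probability at least $1/2$. If not, there is an $(\eta^0\vee\mathcal C)$-measurable operator that is within $e^{-\kappa N/2}$ of $D^j(y)$ with probability at least $1/2$. For $t\le\kappa N/(4\alpha_1)$, its conjugate by $\sigma^t$ is then exponentially close to $D^j(\sigma^ty)$, provided that $y,\sigma^ty\in\Lambda$. Lemma \ref{info} gives $\eps N\ge H(\mathcal C\mid\eta^0)\ge c_1N$ with $c_1>0$ independent of $\eps$. This is false for small $\eps$.

\emph{Step 2: the lower bound.} Suppose that \eqref{apart} holds and that $y,y',\sigma^Ny,\sigma^Ny'\in\Lambda$. The two gradings split the same flag. So some unit vector of $N^j\cap A^i(y)$ has a component of size $\gg e^{-\kappa N/2}$ in $A^{i'}(y')$, for some $i'<i$. Hence $\|h_N|_{N^j}\|\ge e^{\kappa N/2-o(N)}$.

But $h_N(w(\sigma^Ny))=w(\sigma^Ny')$ is bounded. So $w(\sigma^Ny)$ is within $e^{-\kappa N/3}$ of a hyperplane of $w+N^j$, namely the zero set of a coordinate of $h_N$. This hyperplane is determined by $\eta_N(y')$ and $\eta^j_N(y)$. For $0\le t-N\le\kappa N/(4\alpha_1)$, its image at time $t$ is exponentially close to $w(\sigma^ty)$ whenever $\sigma^ty\in\Lambda$. By Lemma \ref{info},
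\[
I\big(\eta_N(y');y\mid\eta^j_N(y)\big)\ge c_2N,
\]
with $c_2>0$ independent of $\eps$. Moreover $H(\eta_N(y')\mid y)=H(\eta_N\mid\eta^0\vee\mathcal C)\ge N(p\log d-\eps)$ by \eqref{entropy}. Adding these, we get
\begin{equation}\label{lower}
\mathsf H\ge N(p\log d+c_2-\eps).
\end{equation}

\emph{Step 3: the position of the leaf at $\sigma^ty'$ is nearly determined.} For $t$ a multiple of $\ell$, let $\mathcal E_t$ be the event that $y$, $\sigma^ty$, $\sigma^ty'$ and $\sigma^{t+\ell}y'$ all lie in $\Lambda$. We claim that for each $\delta>0$ there is $n_0$, independent of $N$, with the following property. If $t\le N-n_0$, and if two pairs $(y,y')$ and $(\tilde y,\tilde y')$ in $\mathcal E_t$ satisfy $\eta^j_N(y)=\eta^j_N(\tilde y)$ and $\eta_t(y')=\eta_t(\tilde y')$, then $|w(\sigma^ty')-w(\sigma^t\tilde y')|<\delta$.

Take a sequence of counterexamples with $N-t\to\infty$. The points $\sigma^ty$ and $\sigma^t\tilde y$ lie in one atom of $\eta_{N-t}$, so along a subsequence they have a common limit $a\in\Lambda$. We may assume that $\sigma^ty'\to b$ and $\sigma^t\tilde y'\to\tilde b$. Then $\eta(b)=\eta(\tilde b)$.

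The two pairs have the same map $h_t$. The vector $w(\sigma^ty)-w(\sigma^t\tilde y)$ lies in $F^j$ and tends to $0$, and $\gr h_t$ is bounded. Therefore $w(b)-w(\tilde b)\in F^{j-1}$. So $b$ and $\tilde b$ have the same measure $m^{j-1}$.

Restrict $h_t$ to the spaces $w+N^{j-1}$ at $\sigma^ty$ and at $\sigma^t\tilde y$. By Lemma \ref{matching}, we may assume that these restrictions converge to affine isomorphisms $P$ and $\tilde P$. Both take $m^{j-1}_a$ to a multiple of $m^{j-1}_b$. They take $w(a)$ to $w(b)$ and to $w(\tilde b)$ respectively. They have the same graded part, namely the restriction of $\lim\gr h_t$. So $\tilde PP^{-1}$ extends to an element of $\cU(\cA)$, and Proposition \ref{nosym} gives $w(b)=w(\tilde b)$. This proves the claim.

\emph{Step 4: the upper bound.} There is $\rho>0$ such that, for $b\in\Lambda$, every leaf within $\rho$ of $w(b)$ has $T^p$-mass at least $\rho$ in $\xi(b)$. Choose $\delta$ so that $\sigma^\ell$ maps $\delta$-balls into $\rho$-balls between points of $\Lambda$.

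Condition on $\eta^j_N(y)$, on $\eta_t(y')$ and on $\mathcal E_t$, and fix one possible leaf at $\sigma^ty'$. By Step 3, each possible value of $\eta_{t+\ell}(y')$ cuts out of this leaf a set of $T^p$-mass at least $\rho d^{-p\ell}$. These sets are disjoint and their total mass is bounded. So there are at most $Cd^{p\ell}$ possible values, where $C$ depends only on $\Lambda$.

Off $\mathcal E_t$, we bound the entropy by the integral of $-\log\nu(\eta_{t+\ell}\mid\eta_t)(y')$. This integral is at most $\eps\ell$ by the choice of $\Lambda$. Thus
\[
H\big(\eta_{t+\ell}(y')\mid\eta_t(y'),\eta^j_N(y)\big)\le \ell p\log d+\eps\ell+\log(2C).
\]
For $\ell$ large, summing over $t$ gives $\mathsf H\le N(p\log d+2\eps)+O(1)$. This contradicts \eqref{lower}.
\end{proof}

\begin{corollary}\label{parallel}
Let $\cW\subset\cL$ be the Zariski closure of the support of $m$. The homogeneous coordinates $(x,u)$ can be chosen so that the leaves in $\cW$ are exactly the sets $\{u=\mathrm{const}\}$.
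\end{corollary}

\begin{proof}
By \eqref{graded}, $\cW$ is homogeneous about $w$. It is smooth at $w$, since otherwise ergodicity would put all of $m$ on its singular locus.

A homogeneous vector of $T_w\cW$ with exponent $\alpha$ is a normal field $(\dot P_i(x))$, where $\dot P_i$ is homogeneous of weight $\mathrm{wt}(u_i)-\alpha$. It vanishes at $\hz$ exactly when $\dot P_i=0$ for all $i$ with $\mathrm{wt}(u_i)\le\alpha$. Equivalently, it annihilates the elements of $I_W$ of weight at most $\alpha$. This last condition does not involve the origin. By Proposition \ref{noshear}, the vector is homogeneous of exponent $\alpha$ at almost every point of $W\cap\xi(\hz)$. So if it vanishes at $\hz$, it vanishes at all these points and is zero.

The kernel of evaluation at $\hz$ is graded, so it is zero. Hence the map $\cW\times\C^p\to U$, $(P,x)\mapsto(x,P(x))$, is an immersion at $(w,0)$. It is dominant by \eqref{fubini}. Being a homogeneous local isomorphism, it is an isomorphism.
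\end{proof}

\section{An algebraic foliation}\label{foliation}

In this section we prove Theorem \ref{rigidity}. We identify $\cW$ with $\C^q$ by Corollary \ref{parallel}. A holomorphic vector field is said to preserve a measure if its real flow does.

\begin{lemma}\label{fields}
No nonzero polynomial vector field on $\cW$ preserves $m$ near $w$. No nonzero polynomial vector field on $W$ preserves $T^p$ near $\hz$.
\end{lemma}

\begin{proof}
Neither measure charges a proper subvariety; for $m$ this follows from \eqref{fubini}. So if the lemma fails, we can move the origin and find, for almost every $y$, such a field of bounded weight that does not vanish at the origin.

The fields of bounded weight that preserve the measure near the origin form an equivariant real vector space. By expansion and recurrence, they preserve the measure everywhere. By \eqref{graded}, one of them is homogeneous and nonzero at the origin. This field lowers weights, so its flow lies in $\cU(W)$ or extends to a flow in $\cU(\cA)$. This contradicts Proposition \ref{nosym}.
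\end{proof}

Fix a block $\Lambda$. A \emph{return time} of $y$ is a $t$ with $\sigma^ty\in\Lambda$. Let $\Lambda'\subset\Lambda$ be a smaller block on which the gap preceding a return time $t$ is uniformly $o(t)$. Let $R_t$ be the map $\sigma^t$ on $\cW$, or on $W$, in homogeneous coordinates. For a holomorphic map $\mathrm{id}+G$ defined near $0$, define $G_t$ by
\[
\mathrm{id}+G_t=R_t\circ(\mathrm{id}+G)\circ R_t^{-1}.
\]
Let $\|G_t\|$ be its supremum on the ball of radius $2$. This makes sense for return times $t\ge t_0$.

\begin{lemma}\label{zoom}
Let $0<\eps<1$. Consider a sequence of points $y\in\Lambda'$ and of maps $G$ tending to $0$ on a fixed ball, with $G(0)\ne0$. Then there are return times $t\to\infty$ with $\|G_t\|=e^{-\eps t+o(t)}$. Along a subsequence, $G_t/\|G_t\|$ converges to a nonzero polynomial vector field.
\end{lemma}

\begin{proof}
For fixed $G$ we have $G_t(0)\to\infty$ along return times. Take the first return time $t\ge t_0$ with $\|G_t\|\ge e^{-\eps t}$. It tends to infinity with the sequence. Choose an earlier return time $t'$ such that $t-t'=o(t)$ and the ball at time $t$ pulls back into the ball at time $t'$. Then $\|G_t\|\le e^{o(t)}\|G_{t'}\|\le e^{-\eps t+o(t)}$.

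The maps $R_t^{\pm1}$ are polynomials of bounded degree with coefficients $e^{O(t)}$, and $R_t^{-1}$ contracts exponentially. So replacing $G$ by its Taylor polynomial of a large fixed order changes $G_t$ by $O(e^{-t})$. The second assertion follows.
\end{proof}

For $y\in\Lambda$, the projection $U\to V$ is injective on a polydisc of fixed size. So $u$ defines a holomorphic foliation $\cF_y$ on a ball of fixed radius about $z$. The \emph{plaque} of $y$ is the leaf of $\cF_y$ through $z$ in a smaller fixed polydisc.

\begin{proposition}\label{separation}
If $y,y'\in\Lambda'$ are close enough, then the plaque of $y$ lies in a leaf of $\cF_{y'}$.
\end{proposition}

\begin{proof}
Take a sequence of counterexamples with $\dist(y,y')\to0$ and work in the coordinates $(x,u)$ of $y$. Let
\[
g_{x,x'}=\mathrm{id}+G(x,x',\cdot)
\]
be the holonomy of $\cF_{y'}$ from the transversal over $x$ to the transversal over $x'$. Then $G\to0$ uniformly, and $G(x,x',0)$ is not identically zero. Let $\lambda$ be the measure $T^p$ on the plaque $\{u=0\}$, and let $\eps>0$ be small.

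\emph{Step 1: choice of two transversals.} We can choose $x_0,x_1$ so that the following hold, with uniform constants:
\begin{enumerate}
\item $G(x_0,x_1,0)\neq0$;
\item $\lambda(B(x_i,\rho))\ge c\rho^{2p+1}$ for $i=0,1$ and all small $\rho$;
\item for all large return times $t$ and all $(x,x')$ within $e^{-2\eps t}$ of $(x_0,x_1)$,
\[
\|G_t(x,x')-G_t(x_0,x_1)\|\le Ce^{-\eps t}\big(\|G_t(x_0,x_1)\|+e^{-t}\big).
\]
\end{enumerate}
Indeed, (1) holds $\lambda\otimes\lambda$-almost everywhere, and a covering argument gives (2) outside a set of small measure.

For (3), the function $\phi_t=\log(\|G_t\|+e^{-t})$ is plurisubharmonic in $(x,x')$ and is $O(t)$. Let $\phi_t^*$ be its supremum over balls of radius $e^{-\eps t}$. Comparing with means over balls of radius $e^{-\eps t/2}$ gives $\|\phi^*_t-\phi_t\|_{L^1}=O(te^{-\eps t/2})$. A Monge--Amp\`ere measure with H\"older potential is H\"older continuous for the $L^1$ distance on uniformly bounded plurisubharmonic functions \cite{DN}. So $(\lambda\otimes\lambda)\{\phi_t^*-\phi_t>1\}$ is exponentially small in $t$. Outside these sets, Cauchy's estimate gives (3).

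\emph{Step 2: rescaling.} Apply Lemma \ref{zoom} to $G(x_0,x_1,\cdot)$. We obtain times $t$, sizes $\delta=e^{-\eps t+o(t)}$ and a nonzero limit field $v$. Rescale the variable $u$ by $R_t$, and label the leaves of $\cF_{y'}$ by the first integral $\pi(x,u)=u+G_t(x,x_1,u)$. By (3), and since $g_{x,x_1}=g_{x_0,x_1}\circ g_{x_0,x}^{-1}$, we have for $|u|\le3/2$
\begin{equation}\label{labels}
\pi=u+\delta v(u)+o(\delta)\ \text{ near }x_0,\qquad \pi=u+o(\delta)\ \text{ near }x_1 .
\end{equation}
Here near means within $e^{-2\eps t}$.

Let $\psi_i(x)\ge0$ be a bump function supported within $\frac12e^{-2\eps t}$ of $x_i$, with $\int\psi_i\,d\lambda=1$. By (2) we may take $\|\psi_i\|_{C^2}\le e^{C\eps t}$, with $C$ independent of $\eps$. Near $x_i$, a leaf of either foliation whose label has modulus at most $5/4$ is a graph within $e^{-ct}$ of the plaque. Since $T$ has H\"older potentials, integration by parts shows that on such a leaf
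\[
\int\psi_i\,T^p=1+O(e^{C'\eps t-c't})=1+o(\delta),
\]
provided that $\eps$ was chosen small enough.

\emph{Step 3: integrating along both foliations.} Let $\varphi\ge0$ be a test function on the unit ball, and put $J_i=d^{qt}\int\psi_i\cdot(\varphi\circ\pi)\,d\mu$. Using \eqref{fubini} for $y'$, we get $J_0=(1+o(\delta))J_1$. Using \eqref{fubini} for $y$ together with \eqref{labels}, we get
\[
J_1=\int\varphi\,dm+o(\delta),\qquad J_0=\int\varphi\,dm+\delta\int d\varphi(v)\,dm+o(\delta),
\]
where $m$ is taken at $\sigma^ty$. Hence $\int d\varphi(v)\,dm=0$ at a limit point of $\sigma^ty$ in $\Lambda$, for every $\varphi$. This contradicts Lemma \ref{fields}.
\end{proof}

Taking $y'$ in the support of $\nu|_{\Lambda'}$, we obtain a small ball $B\subset V$ and a single holomorphic foliation $\cF$ on $B$ such that, with positive probability, $z\in\frac13B$ and the plaque of $y$ is a leaf of $\cF$. Let $\Sigma$ be the graph of the tangent planes of $\cF$ in the Grassmann bundle of $\bP$.

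\begin{lemma}\label{algebraic}
The Zariski closure of $\Sigma$ has dimension $k$ and is invariant under an iterate of $f$.
\end{lemma}

\begin{proof}
For infinitely many $n$, the event above occurs at both times $0$ and $n$ with probability at least some $c>0$. For large $n$, each such orbit defines an inverse branch $g:B\to\frac12B$ of $f^n$, and $\mu(gB)\le d^{-kn}$. So at least $cd^{kn}$ branches occur with positive probability. Each of them preserves $\cF$ on a set of positive $\mu$-measure, hence everywhere. This gives the invariance.

Let $\theta$ be a nowhere vanishing holomorphic $p$-vector field on $B$ that defines $\cF$. The sections of $\Omega^p_{\bP}(p+2)$ embed the Grassmann bundle in a projective space. For a form $P$ of degree $e$ in these sections, put
\[
P_n(z)=P\big(f^n(z),(\textstyle\bigwedge^pDf^n)\theta(z)\big).
\]
This is a section of $f^{n*}L^{e(p+2)}$ over $B$. Suppose that $P_0\not\equiv0$. On each $gB$, the section $P_n$ is a unit times $P_0\circ f^n$. Moreover $\log\|P_n\|\le O(n)$ on $B$, and $\log\|P_n\|\ge-O(n)$ at some point of $\frac12B$. The Chern--Levine--Nirenberg inequality gives, for large $n$ as above,
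\[
cd^{kn}\int_B[P_0=0]\wedge\omega^{k-1}\le\int_{\frac12B}[P_n=0]\wedge(f^{n*}\omega)^{k-1}\le Ced^{kn},
\]
with $C$ independent of $P$. So $P_0$ vanishes to order $O(e)$ at the center of $B$. The sections $P_0$ therefore span a space of dimension $O(e^k)$, and the lemma follows from the growth of the Hilbert function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
Let $V'$ be the normalization of $V$ in the function field of the closure of $\Sigma$. An iterate of $f$, which we again call $f$, lifts to a polarized endomorphism of $V'$. Away from a proper analytic subset, $\Sigma$ is an open subset of $V'$, and $\cF$ extends to an invariant algebraic foliation $\cF\subset T_{V'}$.

Take slopes with respect to $L^{k-1}$. Pullback by $f$ preserves semistability and multiplies slopes by $d$. The map $Df:\cF\to f^*\cF$ is generically an isomorphism, so the smallest slope $a$ of $\cF$ satisfies $a\le da$. Thus $a\ge0$.

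\emph{Case 1: $\deg\cF>0$.} Let $\mathcal G\ne0$ be the part of the Harder--Narasimhan filtration of $\cF$ with positive slopes. By comparison of slopes, the bracket $\bigwedge^2\mathcal G\to\cF/\mathcal G$ and the derivative $\mathcal G\to f^*(\cF/\mathcal G)$ both vanish. So $\mathcal G$ is an invariant foliation. A foliation whose slopes are all positive has algebraic leaves \cite{BM,CP}. The images of these leaves in $V$ form the required invariant family.

\emph{Case 2: $\deg\cF=0$.} We show that this case does not occur. The determinant of $Df|_\cF$ vanishes on a divisor of degree zero, which is therefore empty. So outside a subvariety $E$ of codimension at least $2$, the foliation is regular and $f$ is \'etale along its leaves.

Choose a typical $y\in\Lambda'$ whose plaque is a leaf of $\cF$. Shrink the plaque to a ball $\Pi$ and regard it in a foliation chart of $V'$. The leaves of this chart that meet some $f^{-n}f^{n'}(E)$ in codimension less than $2$ fill a null set. So we may assume that the grand orbit of $z$ avoids them.

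Suppose that $f^n(z_1)=f^n(z)$ with $z_1$ near $z$. The branch $\gamma$ of $f^{-n}\circ f^n$ taking $z$ to $z_1$ continues along every path in the complement of a codimension $2$ subset of $\Pi$. That complement is simply connected and $f$ is finite, so $\gamma$ extends to a holomorphic map $\Pi\to V'$. It is tangent to $\cF$ and satisfies $\gamma^*T=T|_\Pi$.

These maps form a normal family. Indeed, embed $V'$ equivariantly in a projective space. Each $\gamma$ has a lift to the affine cone on which the homogeneous Green function equals a fixed potential of $T|_\Pi$, and these lifts are bounded away from $0$ and $\infty$. The same holds for the inverse branches, which are defined on the leaves through the points $z_1$.

By exactness, the sets $f^{-n}f^n(z)$ equidistribute, so they accumulate at every point $z'$ near $z$ in the support of $T^p|_\Pi$. Passing to the limit, we obtain local automorphisms $\gamma_{z'}$ of $\Pi$ that preserve $T$ and take $z$ to $z'$. They and their inverses form normal families on a fixed neighborhood of $z$.

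Let $z'\to z$ with $z'\ne z$, and let $\gamma_\infty$ be a limit of the $\gamma_{z'}$. The maps $\gamma_\infty^{-1}\gamma_{z'}$ preserve $T^p$, tend to the identity and move $z$. Lemma \ref{zoom} now gives a nonzero polynomial vector field that preserves $T^p$ near the origin of the leaf of some point of $\Lambda$. This contradicts Lemma \ref{fields}.
\end{proof}

\section{From small points to laminations}\label{small}

Suppose that Theorem \ref{main} fails, and take a counterexample $(V,f,Z)$ with $k=\dim V$ minimal. We may assume that $V$ is normal. Points of height zero are preperiodic, so $0<p=\dim Z<k$. Put $Z_n=f^n(Z)$. Since $V$ is irreducible and $f$ is onto, each $Z_n$ has dense orbit under every iterate of $f$.

\begin{lemma}\label{equi}
\begin{enumerate}
\item The Ces\`aro means of the measures $\mu_{Z_n}$ converge to $\mu$.
\item Let $Y$ be an invariant family with members of dimension $r$, and let $T_Y$ be its Green current. Then $k-r\le p$, and there is $c>0$ such that
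\[
T_Y^{k-r}\wedge T^{p+r-k}\ge c\,T^p
\]
on every component of $\mathrm{pr}^{-1}(Z_n)$ that dominates $Z_n$, for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a proper closed subset $E\subset V$, the set of $n$ with $Z_n\subset E$ is the union of finitely many arithmetic progressions and a set of density zero \cite{BGT}. No infinite progression occurs, by density of the orbits. So $(Z_n)$ is generic along a set of density one. Choose a very small point on each $Z_n$, generically, with Galois orbit close to $\mu_{Z_n}$. Yuan's theorem on $V$ gives the claim.

(2) It suffices to treat each residue class of $n$, so we may assume that $Y$ is invariant under $f$. Let $Z'$ be a component of $\mathrm{pr}^{-1}(Z)$ dominating $Z$. By Lemma \ref{family} and the minimality of $k$, it maps onto $Y$, which has dimension $k-r$.

Apply Yuan's theorem to one generic small sequence in $Z'$ and to all the polarizations $aL+bM$ with $a,b>0$. The measures $(aT+bT_Y)^p$ on $Z'$ are then proportional to each other, and so are their mixed terms. The term in the statement has positive mass, because $L$ is big on $Z'$ and $Z'$ dominates $Y$. This proves the inequality for $n=0$. It persists under $f_\Gamma$ with the same constant, and by Lemma \ref{family}(2) every component over $Z_n$ arises in this way.
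\end{proof}

\begin{proposition}\label{limit}
There is a maximal lamination of dimension $p$ such that, for every invariant family and almost every $y$, we have $T_zW+T_zC=T_zV$ for all members $C$ through $z$.
\end{proposition}

We use two facts about a closed positive current $S$ \cite[Chapter III]{De}. First, if $A$ is an analytic set, then $1_AS$ is closed, and the product of $S-1_AS$ with currents having bounded potentials does not charge $A$. Second, if $S$ has bidimension $(p,p)$ and is annihilated by the differentials of a submersion with connected $p$-dimensional fibers, then $S$ is an integral of these fibers.

\begin{proof}
\emph{Step 1: a current on jet space.} Fix an integer $e>1+\chi_1/\chi_{\min}$. Put $J_0=V_{\rm reg}$, and let $J_{i+1}$ be the bundle of $p$-planes in $TJ_i$. The $e$-jets of $p$-dimensional submanifolds of $V_{\rm reg}$ form a locally closed submanifold $J^\circ\subset J_e$. Let $J$ be its closure. Let $S_n$ be the current of integration on the closure of the jets of $Z_n$, multiplied by $d^{-pn}\deg(f^n|_Z)$.

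The masses of the $S_n$ are bounded. Indeed, by induction on $i$, the lift of $f^n|_Z$ to the $i$-th bundle of the analogous tower over $\bP$ is given, on a resolution of $Z$, by a linear system in $a_id^nL+A_i$, where $a_i$ and the ample class $A_i$ do not depend on $n$. So its degree is $O(d^{pn})$.

Let $S$ be a limit of Ces\`aro means of the $S_n$, and let $\nu_0$ be the normalization of $T^p\wedge S$. Since $T$ has continuous potentials, Lemma \ref{equi}(1) shows that $\nu_0$ projects to $\mu$. Over the open set above which $f$ is \'etale we have $f_*S=d^pS$, so $\nu_0$ is invariant.

The ratio of $\omega^p$ to the volume form of $J_{e-1}$ on the tautological plane is a continuous function on $J$. It vanishes on $J\setminus J^\circ$. It gives the ratio of the two corresponding measures for each $S_n$, hence also for $S$. So the part of $S$ on $J\setminus J^\circ$ pushes forward to zero on $V$, and $\nu_0$ is carried by $J^\circ$. On $J^\circ$ the contact forms annihilate each $S_n$, hence $S$.

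\emph{Step 2: transversality.} Let $Y$ be an invariant family, and let $\rho:B\to Y$ be the map given by a section of $\mathrm{pr}$ over a ball $B$. By Lemma \ref{equi}(2),
\[
\rho^*T_Y^{k-r}\wedge T^{p+r-k}\wedge S\ge c\,T^p\wedge S .
\]
Let $A\subset J^\circ$ be the analytic set of jets over $B$ on whose tangent plane $\rho$ has rank less than $k-r$. The contact equations give $\rho^*\beta\wedge1_AS=0$ for every smooth form $\beta$ of bidegree $(k-r,k-r)$. By uniform approximation of potentials, the same holds for $T_Y^{k-r}$. So the left side does not charge $A$, and $\nu_0(A)=0$. There are only countably many families, so the transversality statement holds for all of them at $\nu_0$-almost every jet.

\emph{Step 3: the leaves.} Let $\nu'$ be the natural extension of $\nu_0$. It is a measure on pairs consisting of $\hz$ and a jet at $z$. By \eqref{graded}, the ideal of the jet in $U(\hz)$ is graded, so it contains $q$ homogeneous polynomials with independent differentials. They define a smooth homogeneous subvariety $W$ having this jet, and $W$ is unique by the choice of $e$. So $\nu'$ is an invariant measure on $\Omega$ projecting to $\hat\mu$.

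\emph{Step 4: absolute continuity along the leaves.} Fix a ball $B\subset V_{\rm reg}$. For an inverse branch $g:B\to V_{\rm reg}$ of $f^n$, let $S_g$ be the image under $d^{-pn}f^n_*$ of the part of $S$ over $gB$. The sum of the $S_{g'}$ over the branches $g'$ that extend $g$ by one step is at most $S_g$, since this holds before passing to the limit. Taking decreasing limits of such sums, we obtain a current-valued measure on the set of infinite sequences $\mathbf g$ of branches. Disintegrate it as $\int S_{\mathbf g}\,dP(\mathbf g)$. Almost every $S_{\mathbf g}$ is closed, positive and annihilated by the contact forms. On the set of orbits with $z\in B$ whose past is given by some $\mathbf g$, the measure $\nu'$ is proportional to $\int T^p\wedge S_{\mathbf g}\,dP(\mathbf g)$.

Using countably many balls, it suffices to consider those $\mathbf g$ that identify $B$ with an open subset of an unstable manifold. Fix homogeneous coordinates on it. Every leaf is then, for one of the finitely many splittings $(x,u)$ of the coordinates, a graph $u_i=P_i(x)$ with $\mathrm{wt}(P_i)\le\mathrm{wt}(u_i)$. The jets of these graphs form a closed submanifold $\mathcal Y$ of the corresponding chart of $J^\circ$, with coordinates $(P,x)$. Since $e>\deg P_i$, the contact forms generate the differentials $dP$ on $\mathcal Y$. By the two facts recalled above, the restriction of $T^p\wedge S_{\mathbf g}$ to $\mathcal Y$ is locally an integral of measures $T^p|_W$.

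\emph{Step 5: the density is constant.} Let $\zeta$ be the partition of $\Omega$ by $\xi(\hz)$ and $W$. Almost every point is interior to its atom in its leaf. So by Step 4, the conditional measures of $\nu'$ for $\zeta$ have a density $\theta$ with respect to the normalized restriction of $T^p$. Since $f^*T^p=d^pT^p$, we have
\[
\theta\circ\sigma^n=\theta/\theta_n,
\]
where $\theta_n$ is the $T^p$-mean of $\theta$ on $W\cap\xi_n(\hz)$. By martingale convergence, $\theta\circ\sigma^n\to1$ almost everywhere. Hence $\theta=1$.

The partitions $\sigma^{-n}\zeta$ increase and separate points, so invariant sets are $\zeta$-measurable. Almost every ergodic component of $\nu'$ is therefore a maximal lamination with the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{rigidity} to the lamination of Proposition \ref{limit}. With positive probability, some member $C$ of an invariant family satisfies both $T_zC\subset T_zW$ and $T_zW+T_zC=T_zV$. This gives $p=k$, a contradiction.
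\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By noetherianity, the intersection $X_\infty$ in the statement equals $\overline{\bigcup_{i\ge n}f^i(Z)}$ for some $n$, and $f(X_\infty)=X_\infty$. Choose $a$ such that $f^a$ fixes each irreducible component. Then $X_\infty$ is the union of the closures of the $f^a$-orbits of $f^{n}(Z),\dots,f^{n+a-1}(Z)$. Each of these closures lies in a component, so each component $V$ is one of them. If $Z$ is not preperiodic, the corresponding $f^i(Z)$ is a proper subvariety of $V$ of height zero with dense orbit. By Theorem \ref{main}, $(V,f^a)$ is exceptional. In this case $\dim Z\ge1$, so $\dim V\ge2$.
\end{proof}

\section{Expanding polynomial maps}\label{appl}

\begin{proof}[Proof of Theorem \ref{poly}]
Let $Z$ be the closure in $\bP^n$ of the given subvariety, and let $V$ be a component as in Corollary \ref{cor}, of period $a$. Suppose that $Z$ is not preperiodic. The variety $V$ is not contained in the hyperplane at infinity, so its measure $\mu$ does not charge that hyperplane. By Poincar\'e recurrence, $\mu$ is carried by the compact set of points with bounded orbit. On this set $f^a$ expands by a factor greater than $d^a$. So $\chi_{\min}>\log d^a$ and $(V,f^a)$ is ordinary, which contradicts Corollary \ref{cor}.
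\end{proof}

For example, let $h$ be a homogeneous polynomial map of degree $d$ with $h^{-1}(0)=\{0\}$, and let $-c$ be a regular value of $h$. Then Theorem \ref{poly} applies to $h+\lambda^dc$ for all algebraic $\lambda$ with $|\lambda|$ large, provided that $h$ and $c$ are defined over $\Qbar$. Indeed, this map is conjugate by a homothety to $\lambda^{d-1}(h+c)$. The bounded orbits of the latter stay near the simple zeros of $h+c$, where it expands by a factor $\gg|\lambda|^{d-1}$.

\end{document}
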